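# Regularity and the Moufang property for generalized quadrangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that a generalized quadrangle all of whose points and lines are regular is a Moufang quadrangle of mixed type. We also classify the finite generalized quadrangles all of whose points are regular: they are $W(q)$ and $H(3,q^2)$. Along the way we show that one coregular point forces the parameters of a finite quadrangle to be powers of a single prime.

## 1. Introduction

All generalized quadrangles are thick. We write $x^\perp$ for the set of points collinear with $x$. Noncollinear points, and nonconcurrent lines, are called *opposite*. A point $x$ is *regular* if, for every $y$ opposite $x$, each point collinear with two points of $\{x,y\}^\perp$ is collinear with all of them. Regular lines are defined dually. A point is *coregular* if every line through it is regular.

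For generalized hexagons, Ronan [8] proved that regularity of all points implies the Moufang condition. For quadrangles, the known characterizations need further hypotheses.

- Benson [1] showed that a finite quadrangle of order $(s,s)$ with all points regular is $W(s)$. Schroth [9] extended this to arbitrary quadrangles whose points are all projective. If all points are regular, one projective point suffices [15, 6.2.1].
- Thas and Van Maldeghem [13] classified the finite quadrangles with all points regular, assuming that the associated dual nets satisfy the axiom of Veblen. More recent work of Thas [11] treats translation quadrangles of order $(s,s^2)$ with an additional regular line.
- Struyve and Van Maldeghem [10] showed that a quadrangle with all points and lines regular is mixed, assuming that the dual nets satisfy either the axiom of Veblen or a little Desargues axiom.

The paper [10] records two open problems. One is the conjecture that regularity of all points and lines characterizes the mixed quadrangles (Problem 8 in [15, Appendix E]). The other is to classify the finite quadrangles with all points regular. We solve both.

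**Theorem A.** *All points and lines of a generalized quadrangle are regular if and only if it is a mixed quadrangle.*

The mixed quadrangles are the quadrangles $\mathsf W(\mathbb K,\mathbb K';L,L')$ of [10], called *indifferent* in [14]. They include the symplectic quadrangles in characteristic 2.

**Theorem B.** *All lines of a finite generalized quadrangle are regular if and only if it is $Q(4,q)$ or $Q(5,q)$ for some prime power $q$. Dually, all points are regular if and only if it is $W(q)$ or $H(3,q^2)$.*

A *symmetry* about a line $L$ is a collineation fixing every line that meets $L$. The main step towards Theorem B is a local result.

**Theorem C.** *If a finite generalized quadrangle of order $(s,t)$ has a coregular point, then $s$ and $t$ are powers of the same prime $p$, and there is a symmetry of order $p$ about each line through that point.*

The prime power conclusion was known for translation quadrangles [7, 8.5.2], whose base point is coregular, and for elation quadrangles with $s\le t$ [5]. Theorem C assumes no collineations. We do not settle the case of infinite quadrangles in which only the points are assumed regular.

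### Results used

A line $L$ is an *axis of symmetry* if its symmetries are transitive on the points off $L$ of any other line meeting $L$. *Centres of symmetry* are defined dually. We use four published results.

- **(E1)** If every point is a centre of symmetry and every line is an axis of symmetry, then the quadrangle is mixed [14, (21.10)]. Conversely, all points and lines of a mixed quadrangle are regular. See [10, §2.3] for both statements.
- **(E2)** A finite quadrangle of order $(s,s)$ with all lines regular is $Q(4,s)$ (the dual of [7, 5.2.1]).
- **(E3)** If a finite quadrangle of order $(s,t)$ has a nontrivial symmetry about a line, then $s+t$ divides $st(s+1)$ [7, 8.1.2].
- **(E4)** A finite quadrangle in which every line is an axis of symmetry is classical or dual classical. Indeed, it is half Moufang, hence Moufang [12], so [4] applies.

The covering in Section 3 is modelled on the covering of rectagraphs by cubes [2, §4.3], and the Sylow argument there is in the spirit of [5]. Section 5 borrows ideas from groups with triality and from Hua's identity. Feng and Thas [3] have recently classified the finite quadrangles with a nontrivial symmetry about every point. That gives another route from Theorem C to Theorem B. We give a direct argument, which does not use the classification of finite simple groups.

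## 2. Preliminaries

Let $K,K'$ be opposite lines with $K$ regular. The set $\{K,K'\}^\perp$ of their transversals and the set $R(K,K')=\{K,K'\}^{\perp\perp}$ are the two *reguli* of a *grid*. Every line of one regulus meets every line of the other, and the two reguli cover the same points.

Fix a point $o$, and let $X$ be the set of points opposite $o$. A line not through $o$ meets exactly one line $L$ through $o$, called its *direction*. Its points off $L$ lie in $X$, and we call this set of points an *$L$-line*. The $L$-lines partition $X$. Let $\rho_L$ be the corresponding equivalence relation.

**Lemma 2.1.**

(a) *The collinearity graph on $X$ is connected.*

(b) *A permutation of $X$ that permutes the $L$-lines for every $L$ extends to a collineation fixing every line through $o$.*

(c) *If $L$ is regular, then $\rho_L\rho_M=\rho_M\rho_L$ for every line $M$ through $o$.*

(d) *If $L,M,N$ are distinct, then $\rho_L\cap\rho_M\rho_N$ is the equality relation.*

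*Proof.* (a) If $x,y$ lie in different components, then $\{x,y\}^\perp\subseteq o^\perp$, so $\{x,y\}^\perp=\{o,y\}^\perp$. Thus all points in the component of $x$ are collinear with two fixed opposite points. They are then pairwise noncollinear, which is absurd.

(b) Two distinct $L$-lines pass through the same point of $L$ exactly when no point of one is collinear with a point of the other. So the permutation acts compatibly on $o^\perp\setminus\{o\}$.

(c) An $L$-line and an $M$-line through a common point of $X$ lie in a grid with $L$ and $M$. The other lines of this grid have directions $L$ and $M$.

(d) There are no triangles. ∎

For a regular line $L$, let $S(L)$ be its group of symmetries. It acts semiregularly on the points off $L$. Indeed, a symmetry fixing a point $x\notin L$ fixes every line $K\ni x$ opposite $L$, since it preserves $R(L,K)$. It then fixes $K$ pointwise, and the dual of (a) shows that it is trivial.

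If $L,M$ are distinct concurrent regular lines, then $S(L)$ and $S(M)$ normalize each other and intersect trivially. Hence they commute.

## 3. Proof of Theorem C

Let $o$ be coregular, and let $I$ be the set of $t+1$ lines through $o$. Then $|X|=s^2t$. Take a set $\Omega$ of size $s$ and put $H=\Omega^I$. An *$L$-line of $H$* is obtained by varying coordinate $L$ and fixing the others. A *chart* is a map $\pi:H\to X$ that, for every $L\in I$, maps each $L$-line bijectively onto an $L$-line.

**Lemma 3.1.** *Let $v_0\in H$ and $x\in X$. For each $L\in I$, choose a bijection from the $L$-line through $v_0$ to the $L$-line through $x$, taking $v_0$ to $x$. These bijections extend to a unique chart.*

*Proof.* The *support* of $v\in H$ is the set of coordinates where $v$ differs from $v_0$. Let $v^L$ be obtained by resetting coordinate $L$ to its value in $v_0$. We define $\pi(v)$ by induction on the size of the support, subject to the necessary condition that $\pi(v)\,\rho_L\,\pi(v^L)$ for all $L$.

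Let $L,M$ be distinct members of the support of $v$. Then $\pi(v^L)\,\rho_M\,\pi(v^{LM})\,\rho_L\,\pi(v^M)$. By Lemma 2.1(c), there is a unique point $y$ with $y\,\rho_L\,\pi(v^L)$ and $y\,\rho_M\,\pi(v^M)$. Suppose $y'$ is obtained in the same way from $L$ and a third member $N$ of the support. Then $y\,\rho_L\,y'$, and
$$y\ \rho_M\ \pi(v^M)\ \rho_N\ \pi(v^{MN})\ \rho_M\ \pi(v^N)\ \rho_N\ y'.$$
Lemma 2.1(c),(d) give $y=y'$. So $y$ is independent of the chosen pair, and we must put $\pi(v)=y$.

The resulting map sends $L$-lines into $L$-lines. Suppose $v,w$ agree outside coordinate $L$ and $\pi(v)=\pi(w)$. For $M\ne L$, the points $\pi(v^M)$ and $\pi(w^M)$ are related by both $\rho_L$ and $\rho_M$, so they are equal. Resetting all coordinates other than $L$ in turn shows that $v=w$. ∎

Fix a chart $\pi$. It is surjective by Lemma 2.1(a). Put
$$\Pi=\{g\in \operatorname{Sym}(\Omega)^I:\ \pi g=\pi\}.$$
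If $\pi(v)=\pi(w)$, there is a unique $g\in\operatorname{Sym}(\Omega)^I$ such that $gv=w$ and $\pi g$ agrees with $\pi$ on all lines through $v$. By uniqueness of charts, $g\in\Pi$. Thus $\Pi$ acts regularly on every fibre of $\pi$, and
$$|\Pi|=s^{t-1}/t.$$
By Lemma 2.1(d), distinct points of a fibre differ in at least four coordinates.

Let $p$ be any prime dividing $s$. Let $q$ and $t_p$ be the $p$-parts of $s$ and $t$, and let $P$ be a Sylow $p$-subgroup of $\Pi$. Then $|P|=q^{t-1}/t_p$.

In each coordinate, $P$ leaves invariant a subset of $\Omega$ of size $q$. Indeed, the orbits of size at most $q$ have total size congruent to $s$ modulo $pq$, hence at least $q$. Their sizes are powers of $p$, so some of them have total size exactly $q$.

Take a $P$-orbit in the product of these subsets and delete one coordinate. We obtain $|P|$ words of length $t$, over alphabets of size $q$, at mutual Hamming distance at least 3. The balls of radius 1 about these words are disjoint, so
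$$\frac{q^{t-1}}{t_p}\bigl(1+t(q-1)\bigr)\le q^t .$$
Hence $t_p>t(q-1)/q\ge t/2$, which forces $t_p=t$. This holds for every prime $p$ dividing $s$. Therefore $s$ and $t$ are powers of one prime $p$, and $\Pi$ is a $p$-group.

Fix $L\in I$. The image of $\Pi$ in the $L$-th factor lies in a Sylow $p$-subgroup of $\operatorname{Sym}(\Omega)$. Choose an element of order $p$ in the centre of that subgroup, and let it act on coordinate $L$ only. It commutes with $\Pi$, so it induces a permutation of order $p$ of $X=H/\Pi$. This permutation permutes the lines of each direction and fixes every $L$-line. By Lemma 2.1(b) it extends to a symmetry about $L$. ∎

## 4. Proof of Theorem B

The lines of $Q(4,q)$ and $Q(5,q)$ are regular, since two opposite lines lie in a hyperbolic quadric.

Conversely, suppose that all lines of a finite quadrangle of order $(s,t)$ are regular. By Theorem C, $s$ and $t$ are powers of a prime $p$, and each $S(L)$ is nontrivial. It is a $p$-group, since its order divides $s$. A chart is injective on three-dimensional subcubes, so $s^3\le s^2t$. By (E2) we may assume that
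$$u:=t/s\ge p.$$

**Lemma 4.1.** *For a regulus $R$, the group $\langle S(K):K\in R\rangle$ is transitive on $R$ and fixes each line of the opposite regulus. The collineation group is flag-transitive.*

*Proof.* We use Gleason's argument [6]. A symmetry of order $p$ about $K\in R$ fixes no other member of $R$. So the orbit containing $K$ has size $1$ modulo $p$, and every other orbit has size $0$ modulo $p$. As $K$ is arbitrary, there is only one orbit.

It follows that the stabilizer of a line is transitive on its points. Any two lines have a common opposite line, so the collineation group is also transitive on lines. ∎

For a point $x$, let $E_x$ be generated by the centres of the groups $S(L)$ with $L\ni x$. It is abelian, fixes every line through $x$, and centralizes $S(L)$ for every $L\ni x$. Also $gE_xg^{-1}=E_{gx}$ for every collineation $g$.

**Lemma 4.2.** *For every flag $(o,L)$, the group $E_o$ is transitive on the $L$-lines.*

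*Proof.* On $\mathbb R^X$ consider three orthogonal projections: $P_L$ averages over the $L$-lines, $Q_L$ averages over the sets of $st$ points with a given neighbour on $L$, and $J$ averages over $X$. The $P_L$ commute by Lemma 2.1(c). Moreover,
$$P_L\sum_{M\ne L}P_M=u(P_L-Q_L)+tJ. \tag{1}$$
To check this, compare $(x,y)$-entries. Both equal $t/s^2$ if $x,y$ lie on the same $L$-line. Both equal $0$ if they lie on distinct $L$-lines through one point of $L$. Otherwise both equal $1/s^2$.

Let $f$ be a common eigenvector of the $P_L$ with $Jf=0$, and let $m$ be the number of $L$ with $P_Lf=f$. For such an $L$, (1) gives $(m-1)f=u(f-Q_Lf)$. Since $Q_L$ is a projection, $m\in\{0,1,1+u\}$.

Let $E_o$ have $n$ orbits on $X$ and $d+1$ orbits on $L$-lines. By flag-transitivity, $d$ is independent of $L$. Let $V$ be the space of $E_o$-invariant functions killed by $J$. It has dimension $n-1$, and each $P_L$ has rank $d$ on it. Let $m_1,m_2$ be the multiplicities of the eigenvalues $1$ and $1+u$ of $\sum_LP_L$ on $V$. Taking traces gives
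$$(t+1)d=m_1+(1+u)m_2,\qquad m_1+m_2<n. \tag{2}$$
The eigenspace for $1$ is a direct sum of $t+1$ common eigenspaces, one for each $L$. The stabilizer of $o$ permutes them transitively, so $t+1$ divides $m_1$.

The centre of $S(L)$ acts semiregularly on each $L$-line, so an $L$-line meets at most $s/p$ orbits of $E_o$. Hence $n\le(d+1)s/p$. Now (2) gives
$$td<(d+1)(s+t)/p\le\tfrac34\,t(d+1).$$
Thus $d\le2$ and $n\le 3s/p\le3t/p^2$.

By (E3), $1+u$ divides $t(s+1)$, hence divides $s+1$. Therefore $t=su\equiv1\pmod{1+u}$, and $\gcd(t+1,u+1)$ divides $2$. By (2), $m_2$ is a multiple of $t+1$ if $p=2$, and of $(t+1)/2$ if $p$ is odd. But $n\le3t/4$ in the first case and $n\le t/3$ in the second. So $m_1=m_2=0$, and $d=0$. ∎

**Lemma 4.3.** *Every line $M$ is an axis of symmetry.*

*Proof.* For $x\in M$, let $V_x$ be the set of lines through $x$ other than $M$. Let $\mathcal G$ be the set of grids containing $M$. For $G\in\mathcal G$, let $G_x$ be its line in $V_x$. If $x\ne y$, then $G\mapsto(G_x,G_y)$ is a bijection $\mathcal G\to V_x\times V_y$.

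Let $C_x$ be the pointwise stabilizer of $M$ in $E_x$. By Lemma 4.2, the abelian group $E_x$ is transitive on $M\setminus\{x\}$. So $C_x$ is the stabilizer in $E_x$ of any $y\in M\setminus\{x\}$. It is transitive on $V_y$, again by Lemma 4.2, and trivial on $V_x$. Hence $C=\langle C_x:x\in M\rangle$ is transitive on $\mathcal G$.

For $x\neq y$, the groups $C_x,C_y$ normalize each other, and their intersection is trivial on $\mathcal G$. So $C$ induces an abelian group on $\mathcal G$. An element of $C$ fixing one grid therefore fixes all of them, and lies in $S(M)$.

For $L\in V_x$, let $A_L$ be the regular abelian group induced by $E_x$ on $L\setminus\{x\}$. For $G\in\mathcal G$, let $F_G$ be the set of lines of $G$ opposite $M$. Identifying $F_G$ with $G_x\setminus\{x\}$ turns $A_{G_x}$ into a permutation group $A_G$ on $F_G$. This group does not depend on $x$, because Lemma 4.1 gives a collineation taking $G_x$ to $G_y$ and fixing every line of $F_G\cup\{M\}$. The group $C$ permutes the $A_G$ by conjugation, and $S(M)$ centralizes each of them.

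Fix $G^0\in\mathcal G$ and $a\in A_{G^0}$. By the preceding remarks,
$$a_{cG^0}=cac^{-1}\qquad(c\in C)$$
defines an element $a_G\in A_G$ unambiguously for every $G\in\mathcal G$. Suppose $G_x=G'_x=L$. Then $G'=cG$ for some $c\in C_x$, and $c$ acts on $L\setminus\{x\}$ as an element of the abelian group $A_L$. So $a_G$ and $a_{G'}$ induce the same permutation of $L\setminus\{x\}$.

The $a_G$ therefore define one permutation of the points off $M$. Extend it by the identity on $M$. It preserves every line meeting $M$ and permutes the lines opposite $M$, so it is a symmetry. Since $A_{G^0}$ is transitive, $M$ is an axis of symmetry. ∎

By (E4), and since $s<t$, the quadrangle is $Q(5,q)$ or $H(4,q^2)$. The latter has order $(q^2,q^3)$, which contradicts (E3). This proves Theorem B. ∎

## 5. Proof of Theorem A

Now suppose that all points and lines are regular, with no finiteness assumption. By (E1) and duality, it suffices to show that every point $o$ is a centre of symmetry. We use regularity of points in the following form.

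> **(R)** If $x,y$ are opposite, then a point collinear with two points of $\{x,y\}^\perp$ is collinear with all of them.

### 5.1. Coordinates at a corner

A *corner* $(o;L,M)$ consists of a point and two distinct lines through it. Put $A=L\setminus\{o\}$ and $B=M\setminus\{o\}$, and let $\mathcal G$ be the set of grids containing both $L$ and $M$.

A point of $X$ has unique neighbours $a\in A$ and $b\in B$, and lies in a unique $G\in\mathcal G$. This identifies $X$ with $A\times\mathcal G\times B$. The $L$-lines are the sets $(a,G,*)$, and the $M$-lines are the sets $(*,G,b)$. We use the same symbols for the corresponding full lines.

By (R), the set of neighbours of $(a,G,b)$ in $o^\perp$ does not depend on $G$. Denote it by $\langle a,b\rangle$. Again by (R), two distinct sets of this form share at most one point.

For a line $N\ne L,M$ through $o$, let $T_N$ be the group of all
$$f=(f_A,f_{\mathcal G},f_B)\in\operatorname{Sym}(A)\times\operatorname{Sym}(\mathcal G)\times\operatorname{Sym}(B)$$
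that preserve every $N$-line. We do not assume that these maps are collineations.

**Lemma 5.1.** *$T_N$ is an elementary abelian 2-group. It acts regularly on each $N$-line, on $A$, and on $B$.*

*Proof.* Call an ordered pair of distinct points on an $N$-line an *edge*. Its ends $x=(a,G,b)$ and $x'=(a',G',b')$ differ in all three coordinates. So an edge is determined by its first point and any one coordinate of its second point. We record the edge as three pairs $(a,a')$, $(G,G')$, $(b,b')$.

*(i) If one coordinate of $x$ is changed arbitrarily, there is a unique edge with the new first point and with the other two pairs unchanged.*

For $a$ and $b$, this is Lemma 2.1(c). For $G$, let $n=xx'\cap N$. The point $y=(a,G_1,b)$ is collinear with $n$. Let $y'$ be the point of $yn$ collinear with $a'$. It is collinear with $n,a'\in\langle a',b'\rangle$, hence with $b'$. So $(y,y')$ is the required edge.

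*(ii) Reversing any one of the three pairs gives an edge.*

Put $y=(a',G,b)$ and $y'=(a,G',b')$. The points $y,x',a$ lie in $\{x,a'\}^\perp$, and $y'$ is collinear with $x'$ and $a$. So $y'$ is collinear with $y$. The line $N$ meets the transversals $M$ and $xx'$ of the opposite lines $xy$ and $x'y'$, so it also meets $yy'$. This reverses $(a,a')$. The case of $(b,b')$ is symmetric. Reversing both of these, and then the whole edge, reverses $(G,G')$.

Fix an edge. For $a_1\in A$, let $(a_1,f_Aa_1)$ be the pair that replaces $(a,a')$ in (i). Define $f_{\mathcal G}$ and $f_B$ similarly. By (ii), all three maps are involutions.

Replacements in two different coordinates commute, since both orders give edges with the same first point and a common pair. So when all three coordinates are replaced, any one of them may be replaced first. Hence $(z,fz)$ is an edge for every $z\in X$. Thus $f$ is an involution in $T_N$ with $fx=x'$.

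If $g\in T_N$ fixes some $a\in A$, it fixes all points $(a,G,b)$. Then $g_{\mathcal G}$ and $g_B$ are trivial, so $g$ fixes every point of $X$. Since each $N$-line projects bijectively onto $A$ and onto $B$, the lemma follows. ∎

Put $\mathcal T=\bigcup_N(T_N\setminus\{1\})$.

Collinearity defines a bijection, the *perspectivity*, between any two opposite lines. Write $[K_0,\dots,K_n]$ for the composite of the perspectivities $K_0\to\dots\to K_n$, where a step between equal lines is the identity. For $f\in T_N$ we have
$$[M,(a,G,*),(fa,fG,*),M]=f_B,\qquad [L,(*,G,b),(*,fG,fb),L]=f_A, \tag{3}$$
where $f_A$ and $f_B$ are extended to fix $o$.

The line $N$ and the $T_N$-images of a given $L$-line form a regulus, since they are the transversals of $L$ and an $N$-line. The same holds for the images of an $M$-line.

**Lemma 5.2.** *The following hold, as do the statements with $A$ and $B$ interchanged.*

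(a) *If $a\ne a'$ and $G\ne G'$, there is a unique $f\in\mathcal T$ with $fa=a'$ and $fG=G'$.*

(b) *Two elements of $\mathcal T$ that agree at some $a\in A$ and at some $b\in B$ are equal.*

(c) *If $f,g\in\mathcal T$ are distinct and $fa=ga$, there is $h\in\mathcal T$ with $ha=fa$ that agrees with $fg$ on $\mathcal G$ and on $B$.*

(d) *If $1\ne f\in T_N$ and $G\in\mathcal G$, then $\{1\}\cup\{g_B:g\in\mathcal T,\ gG=fG\}$ is the group $(T_N)_B$ induced by $T_N$ on $B$.*

*Proof.* (a) The image of $(a,G,b)$ must be its unique neighbour on the line $(a',G',*)$. This neighbour lies in $X$, and the joining line has direction different from $L$ and $M$. Apply Lemma 5.1.

(b) Let the elements be $f\in T_N$ and $g\in T_{N'}$. The distinct sets $\langle a,b\rangle$ and $\langle fa,fb\rangle$ share a point of $N$ and a point of $N'$. So $N=N'$, and then $f=g$.

(c) Put $a'=fa$. For $x=(a,G,b)$, the points $x$, $fgx$ and $a'$ lie in $\{gx,a\}^\perp$. The point $y=(a',fgG,fgb)$ is collinear with the last two, hence with $x$. By (a), $fgG\ne G$. So $y=hx$ for some $h\in\mathcal T$. This $h$ is independent of $b$ by (a), and independent of $G$ by (b).

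(d) Let $K_1,K_2,K_3$ be any pairwise opposite lines that meet $L$ and do not lie in one regulus. For $\{i,j,k\}=\{1,2,3\}$, let $N_i$ be the line of $R(K_j,K_k)$ through $K_i\cap L$. Let $D_i$ be the group induced on $K_i$ by the group $T_{N_i}$ of the corner $(K_i\cap L;L,K_i)$. By (3),
$$D_i=\{[K_i,K_j,K,K_i]:K\in R(K_j,K_k),\ K\ne N_i\}.$$

In the corner belonging to $K_1$, write $K_2=(a,G,*)$ and $K_3=(a',G',*)$. Then $R(K_1,K_3)\setminus\{N_2\}$ consists of $K_1$ and the lines $(c,G',*)$ with $c\ne a$. Conjugation by $[K_2,K_1]$ carries $[K_2,K_1,K,K_2]$ to $[K_1,K,K_2,K_1]$. By (3) and (a), it therefore carries $D_2$ to
$$D=\{1\}\cup\{g_B:g\in\mathcal T,\ gG=G'\}.$$
This set is symmetric in $G$ and $G'$, so $[K_3,K_1]$ likewise carries $D_3$ to $D$.

Consequently $[K_2,K_1,K_3]$ carries $D_2$ to $D_3$. It differs from $[K_2,K_3]$ by the element $[K_3,K_2,K_1,K_3]$ of $D_3$. Hence $[K_2,K_3]$ also carries $D_2$ to $D_3$. The numbering of the three lines was arbitrary, so $[K_2,K_1]$ carries $D_2$ to $D_1$. Thus $D=D_1$.

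Now take $K_1=M$, $K_2=(a,G,*)$ and $K_3=(fa,fG,*)$. Then $N_1=N$, and (d) follows. ∎

For distinct $q,r\in A$, parts (a) and (c) show that
$$\Lambda_{qr}=\{1\}\cup\{g_{\mathcal G}:g\in\mathcal T,\ gq=r\}$$
is an elementary abelian 2-group acting regularly on $\mathcal G$. We will show that it does not depend on $q,r$, and then that it gives the required symmetries.

### 5.2. Inversions

Fix $1\ne f\in T_N$. Put $W=(T_N)_A$ and $U=(T_N)_B$, and write these groups and their actions additively. For $G\in\mathcal G$, put
$$\mathcal T_G=\{g\in\mathcal T:gG=fG\}.$$
By Lemma 5.2(a),(d), the rule $g_A\mapsto g_B$ for $g\in\mathcal T_G$ defines a bijection
$$\iota_G:W\setminus\{0\}\to U\setminus\{0\}.$$

Each line $N'$ with $(T_{N'})_A=W$ and $(T_{N'})_B=U$ defines an isomorphism $W\to U$, namely $g_A\mapsto g_B$ for $g\in T_{N'}$. Let $\Theta$ be the set of these isomorphisms, and let $\theta\in\Theta$ be the one defined by $N$. Lemma 5.2(b),(d) give:

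- **(Θ1)** Distinct members of $\Theta$ agree only at $0$.
- **(Θ2)** For each $G$ and each $w\ne0$, some $\varphi\in\Theta$ satisfies $\varphi w=\iota_Gw$.

For orientation, in a symplectic quadrangle of characteristic 2 one can choose coordinates in which $\Theta$ consists of multiplications and $\iota_G(w)=w^{-1}$.

**Lemma 5.3.** *For all $\varphi\in\Theta$ and $G\in\mathcal G$, we have $\iota_G\varphi^{-1}\iota_G=\varphi$ on $W\setminus\{0\}$.*

*Proof.* Consider elements $(w,\lambda,u)\in\mathcal T$ with $w\in W$ and $u\in U$. If $(w,\lambda,u)$ and $(w,\lambda',u')$ are two distinct such elements, then
$$(w,\lambda\lambda',u+u')\in\mathcal T.$$
Indeed, for each $a\in A$, Lemma 5.2(c) gives an element with these last two components that takes $a$ to $a+w$. By Lemma 5.2(a) for $B$, that element is independent of $a$. Symmetrically, distinct elements $(w,\lambda,u)$ and $(w',\lambda',u)$ yield $(w+w',\lambda\lambda',u)\in\mathcal T$.

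Let $(w,\lambda,u)\in\mathcal T_G$ and put $w'=\varphi^{-1}u$. We must show that $\iota_Gw'=\varphi w$. This is clear if $w'=w$, so assume $w'\ne w$. Write the elements of the group $T_{N'}$ defining $\varphi$ as $(v,\mu_v,\varphi v)$ with $v\in W$. Combine $(w,\lambda,u)$ successively with the elements for $v=w$, $v=w+w'$ and $v=w'$. The two rules give the following members of $\mathcal T$:
$$(w,\ \lambda\mu_w,\ u+\varphi w),\qquad (w',\ \lambda\mu_{w'},\ u+\varphi w),\qquad (w',\ \lambda,\ \varphi w).$$
The last has middle component $\lambda$, so it lies in $\mathcal T_G$. ∎

**Lemma 5.4.** *The permutations $\theta^{-1}\iota_G$, for $G\in\mathcal G$, commute with one another.*

*Proof.* Let $x,y,z$ be distinct points of $L$, and let $J,J'\ne L$ be distinct lines through $x$. In the corner $(x;L,J)$, a unique element of $T_{J'}$ interchanges $y$ and $z$. Let $\sigma(J,J';y,z)$ be the involution it induces on $L$, fixing $x$.

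*Step 1: each inversion is one of these involutions.* Choose $q\in A$, and put $r=fq$ and $G'=fG$. Let $\tau_q$ be the permutation of $L$ that interchanges $o$ and $q$ and sends $q+w$ to $q+\theta^{-1}\iota_Gw$ for $w\neq 0$. We claim that
$$\tau_q=\sigma(J,J';o,q),\qquad\text{where }J=(r,G,*),\quad J'=(r,G',*). \tag{4}$$

Choose $b\in B$. Let $K=(*,G,b)$, and let $K'$ be the $N$-line through $x=(q,G',b)$. These lines meet $J$ in the distinct points $(r,G,b)$ and $fx=(r,G,fb)$. So $L,K,K'$ are pairwise opposite.

We first show that $\tau_q=[L,K,K',L]$. The right side acts by
$$o\mapsto b\mapsto x\mapsto q,\qquad q\mapsto(q,G,b)\mapsto K'\cap N\mapsto o.$$
For $w\ne0$, put
$$b'=b+\iota_Gw,\qquad y=(q+w,G,b),\qquad z=(q,G',b').$$
Let $v$ be the point of $K'$ with third coordinate $b'$. Its first coordinate is $q+\theta^{-1}\iota_Gw$. The points $b,z,v$ lie in $\{x,b'\}^\perp$. The point $y$ is collinear with $b$, and with $z$ by the definition of $\iota_G$. By (R) it is collinear with $v$. So $[L,K,K',L]$ acts by $q+w\mapsto y\mapsto v\mapsto\tau_q(q+w)$, as required.

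Both $J$ and $(*,G',b)$ meet each of $K,K',J'$. Hence $J'\in R(K,K')$. In the corner $(r;L,J)$, the line $K'$ is therefore a $T_{J'}$-image of $K$. Now (3) proves (4).

*Step 2: a relation between three involutions.* Let $x_1,x_2,x_3$ be distinct points of $L$, and let $J_i,J_i'\ne L$ be distinct lines through $x_i$. Suppose that each of the triples
$$(J_1,J_2,J_3),\qquad(J_1,J_2',J_3'),\qquad(J_1',J_2,J_3')$$
lies in a regulus. Put $\sigma_i=\sigma(J_i,J_i';x_j,x_k)$ for $\{i,j,k\}=\{1,2,3\}$. Then
$$\sigma_1\sigma_3\sigma_1=\sigma_2. \tag{5}$$

To see this, note that Step 1 holds for every corner and every $f$. Apply it in the corner $(x_1;L,J_1)$, with $G,G'$ the grids of the first two triples, and with $f$ determined by $fx_2=x_3$ and $fG=G'$. The third triple shows that $f\in T_{J_1'}$, so $f_A=\sigma_1$. By (4), $\tau_{x_2}=\sigma_3$ and $\tau_{x_3}=\sigma_2$. Finally, the translation $f_A$ conjugates $\tau_{x_2}$ to $\tau_{x_3}$, by their definitions.

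*Step 3: commutativity.* Return to the original corner and the original $f,q,r$. Write $\Lambda=\Lambda_{qr}$ additively, and identify $\mathcal G$ with $\Lambda$ by choosing an origin. Label the lines other than $L$ through $o$, $q$ and $r$ by elements of $\Lambda$, as follows.

- The lines $(q,G,*)$ and $(r,G,*)$ have label $G$.
- The line $M$ has label $0$.
- Any other line $N'$ through $o$ has label $g_{\mathcal G}$, where $g\in T_{N'}$ and $gq=r$.

Three lines through $o,q,r$ with labels $i,j,k$ then lie in a regulus exactly when $i+j+k=0$. Put $e=f_{\mathcal G}$ and define
$$\alpha_i=\sigma(i,i+e;q,r),\qquad\beta_j=\sigma(j,j+e;o,r),\qquad\gamma_k=\sigma(k,k+e;o,q),$$
using lines through $o$, $q$ and $r$ respectively.

If $i+j+k=0$, the hypothesis of Step 2 holds for every ordering of $o,q,r$. So conjugation by any one of $\alpha_i,\beta_j,\gamma_k$ interchanges the other two. It follows that $\gamma_k\gamma_{k'}$ conjugates every $\alpha_i$ to $\alpha_{i+k+k'}$ and every $\beta_j$ to $\beta_{j+k+k'}$. Since $\gamma_k=\alpha_i\beta_j\alpha_i$ whenever $i+j=k$, the product $\gamma_k\gamma_{k'}$ centralizes $\gamma_k$. Thus $\gamma_k$ and $\gamma_{k'}$ commute.

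By (4), $\gamma_G(q+w)=q+\theta^{-1}\iota_Gw$ for $w\ne0$. The lemma follows. ∎

**Lemma 5.5.** *The map $\iota_G$ does not depend on $G$.*

*Proof.* Let $\iota,\iota'$ be two of these maps, and put $\delta=\iota^{-1}\iota'$. The permutations $\theta^{-1}\iota$ and $\theta^{-1}\iota'$ have square $1$ by Lemma 5.3 and commute by Lemma 5.4. Hence $\delta^2=1$.

Fix $w\ne0$. By (Θ2), choose $\varphi,\psi\in\Theta$ with $\varphi w=\iota w$ and $\psi w=\iota'w$. Put $\kappa=\psi^{-1}\varphi\in\operatorname{Aut}(W)$. Lemma 5.3 gives
$$\iota\kappa=\psi\iota^{-1}\varphi=\psi\varphi^{-1}\iota,$$
and likewise $\iota'\kappa=\psi\varphi^{-1}\iota'$. Therefore $\delta$ commutes with $\kappa$. Also,
$$\delta w=\iota^{-1}\psi w=\psi^{-1}\iota w=\kappa w.$$
Hence $\kappa^2w=\delta^2w=w$, so $\kappa$ fixes $w+\kappa w$. By (Θ1), either $\kappa=1$ or $w+\kappa w=0$. In both cases $\kappa w=w$, that is, $\iota w=\iota'w$. ∎

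### 5.3. Conclusion

By Lemmas 5.5 and 5.2(b), the set $\mathcal T_G$ is independent of $G$. Since $f$ was arbitrary, two elements of $\mathcal T$ that agree at one member of $\mathcal G$ agree on all of $\mathcal G$. So if we fix one of the regular abelian groups $\Lambda=\Lambda_{qr}$, then $g_{\mathcal G}\in\Lambda$ for every $g\in\mathcal T$.

For $\lambda\in\Lambda$, consider the permutation
$$(a,G,b)\mapsto(a,\lambda G,b)$$
of $X$. It commutes with every $T_N$, so it permutes the $N$-lines for each $N\ne L,M$. It also permutes the $L$-lines and the $M$-lines. By Lemma 2.1(b), it extends to a collineation fixing every line through $o$. Each point of $X$ has the same neighbours in $o^\perp$ as its image, so this collineation fixes $o^\perp$ pointwise.

These collineations are transitive on
$$\{a,b\}^\perp\setminus\{o\}=\{(a,G,b):G\in\mathcal G\}.$$
Thus every point is a centre of symmetry. Dually, every line is an axis of symmetry, and (E1) proves Theorem A. ∎
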